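\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{defi}{Definition}[section]
\newtheorem{prop}[defi]{Proposition}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\RH}{\mathbf{H}_{\mathbb{R}}}
\newcommand{\CH}{\mathbf{H}_{\mathbb{C}}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\B}{{\rm B}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\defl}{\mathrel{\mathop:}=}

\begin{document}

\title[Real hyperbolic $3$-space in the complex hyperbolic plane]{A quasi-isometric embedding of real hyperbolic $3$-space into the complex hyperbolic plane}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The complex hyperbolic plane has no totally geodesic hypersurface. We show that it nevertheless contains a quasi-isometric copy of real hyperbolic $3$-space. The embedding comes from a quasisymmetric embedding of the Euclidean plane into the first Heisenberg group. More precisely, we prove that the plane with the distance $|p-q|^\alpha$ admits a biLipschitz embedding into the Heisenberg group if and only if $1/2<\alpha<2/3$.
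\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A basic problem in the large-scale geometry of symmetric spaces is to decide which of them embed quasi-isometrically into which others, see \cite{FW}. In rank one, Bonk and Schramm \cite{BS} showed that every such space embeds into a real hyperbolic space $\RH^m$ of large enough dimension. Little is known when the dimensions are close.

Consider embeddings of $\RH^m$ into the complex hyperbolic space $\CH^n$, with $n\geq2$. There are totally geodesic ones for $m\leq n$. On the other hand, a quasi-isometric embedding induces a quasisymmetric embedding $S^{m-1}\to S^{2n-1}$ of the spheres at infinity. This is topologically impossible for $m>2n$. For $m=2n$ the boundary map would be onto, whereas Pansu \cite{Pansu} proved that the two spheres have different conformal dimensions. Among rank one spaces of dimension at most four, these arguments leave exactly one case undecided, and to our knowledge it has remained open: does $\RH^3$ embed quasi-isometrically into $\CH^2$? We show that it does.

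\begin{thm}\label{hyp}
\leavevmode
\begin{itemize}
\item[i)] There is a quasi-isometric embedding $\RH^m\to\CH^2$ if and only if $m\leq 3$.
\item[ii)] For all $n\geq2$ and $\alpha\in(1/2,2/3)$ there is a map $\iota:\RH^{n+1}\to\CH^n$ such that
\[ \sup_{P,Q}\,\bigl|\dist(\iota(P),\iota(Q))-\alpha\dist(P,Q)\bigr|<\infty. \]
\end{itemize}
\end{thm}

Here the curvature of $\CH^n$ is normalized to lie in $[-4,-1]$.

The work takes place at infinity. The boundary of $\CH^2$ minus a point is the Heisenberg group $\He=\R^2\times\R$. Its points are written $P=(P_h,P_z)$, and its product and contact form are
\[ PQ=(P_h+Q_h,\;P_z+Q_z+\tfrac12P_h\times Q_h),\qquad \theta=dP_z-\tfrac12P_h\times dP_h, \]
where $\times$ is the determinant. A curve is {\em horizontal} if $\theta$ vanishes on it. We denote by $d$ the Carnot-Carath\'eodory distance, which the dilation $\delta_r(P)=(rP_h,r^2P_z)$ multiplies by $r$. We call a map $F$ from a Euclidean space to a metric space an {\em $\alpha$-snowflake embedding} if, for some $C$ and all $p,q$,
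\begin{equation}\label{snow}
C^{-1}|p-q|^\alpha\leq d(F(p),F(q))\leq C|p-q|^\alpha.
\end{equation}
Such maps are quasisymmetric. Theorem~\ref{hyp} is a consequence of the first part of our second result.

\begin{thm}\label{main}
Let $\alpha>0$.
\begin{itemize}
\item[i)] If $1/2<\alpha<2/3$, then there is an $\alpha$-snowflake embedding $\R^2\to\He$. In particular, the plane embeds quasisymmetrically into $\He$.
\item[ii)] For all other values of $\alpha$ there is none.
\end{itemize}
\end{thm}

Earlier work concerns the upper bound in \eqref{snow} alone. Gromov \cite{Gromov} showed that there is no $C^\alpha$ embedding of a surface into $\He$ for $\alpha>2/3$, and the same was conjectured for $\alpha>1/2$, see \cite{LZ}. Wenger and Young \cite{WY} constructed topologically nontrivial, but not injective, $C^\alpha$ maps for every $\alpha<2/3$. Schikorra \cite{Sch} recently found $C^\alpha$ embeddings of $(n+1)$-balls into the $n$th Heisenberg group for $n\geq3$ and some $\alpha>1/2$. An appendix to his paper describes an approach to $n=1$, presented there as unverified. A H\"older embedding gives no information about Theorem~\ref{hyp}, even if its inverse is H\"older with some other exponent. The point of \eqref{snow} is that the two bounds match, so that the distortion does not accumulate from one scale to the next.

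Our construction is related to an idea of Le Donne and Z\"ust \cite{LZ}. For $\alpha>1/2$, the height gained along a $C^\alpha$ curve in $\He$ is the signed area swept by its projection. Hence every Lipschitz loop in the domain of a $C^\alpha$ surface projects to a curve whose winding number has integral zero, and regions of positive degree are always balanced by regions of negative degree. From this they deduced that the surface folds at arbitrarily small scales and meets many vertical lines in sets containing Cantor sets.

A similar balance of areas appears in our construction. For a smooth surface $F$, its failure is measured by the form $F^*\theta$. A first corrugation cancels most of this form by inserting small loops of the right signed area. A second one lengthens the horizontal curves of the surface by detours whose signed areas cancel in pairs. After a dilation we have again a smooth surface, and its constants do not depend on those of $F$. The process can thus be repeated indefinitely.

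Iterated corrugations go back to Nash and Kuiper \cite{Nash,Kuiper}, and they are applied to contact forms in \cite{Sch}. For snowflake hypersurfaces of Euclidean spaces see \cite{DT}. Helices were used by Kozhevnikov, and then by Antonelli and Young, to shorten vertical curves in $\He$, see \cite{AY}.

Section~\ref{prelim} collects some tools. Section~\ref{corr} contains the two corrugations and the inductive step, Proposition~\ref{step}. In Section~\ref{limit} we pass to the limit and prove Theorem~\ref{main}~i) and Theorem~\ref{hyp}. Section~\ref{range} proves Theorem~\ref{main}~ii). For $n\geq3$ we do not determine the largest $m$ such that $\RH^m$ embeds into $\CH^n$. By the above it lies between $n+1$ and $2n-1$.

\section{Preliminaries: collars, strips, and shifts along a flow}\label{prelim}

Let $d_R\leq d$ be the distance of the left-invariant Riemannian metric $|dP_h|^2+\theta^2$. Both distances are left-invariant and proper, and they induce the same topology. So each is small, or bounded, whenever the other is. For a smooth map $F=(F_h,F_z)$ into $\He$ we set $DF\defl(dF_h,F^*\theta)$. This is a $1$-form with values in $\R^3$.

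\begin{defi}[Tame family]
A family $\cF$ of smooth maps $\R^2\to\He$ is {\em tame} if there are positive constants $c,C_0,C_1,\dots$ such that every $F\in\cF$ satisfies
\begin{itemize}
\item[(T1)] $|\nabla^jDF|\leq C_j$ for all $j\geq0$,
\item[(T2)] $|F^*\theta|\geq c$,
\item[(T3)] $d_R(F(p),F(q))\geq c\min\{|p-q|,1\}$ for all $p,q$.
\end{itemize}
\end{defi}

In this section and the next, $F$ belongs to a tame family $\cF$ and $M$ is a large parameter. The constants in $\lesssim$ and $O(\cdot)$, and those implied by the word ``bounded'', may depend on $\cF$, on $\alpha$, and on the order of a derivative. They never depend on $F$, on $M$, or on the point. The symbol $o(1)$ refers to $M\to\infty$ and is uniform in the same sense. An {\em absolute} constant does not depend on $\cF$ or $\alpha$ either.

Let $(H,V)$ be the positive orthonormal frame on $\R^2$ with $F^*\theta(H)=0$ and $F^*\theta(V)>0$, and let $(H^\flat,V^\flat)$ be its dual. These have bounded derivatives of all orders. The first lemma is a uniform version of a standard fact of contact geometry: near the surface, points of $\He$ can be viewed as pairs formed by a point of the plane and a direction $H+xV$.

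\begin{lem}\label{collar}
There are $x_0\gtrsim1$ and a smooth map $\Phi:\R^2\times(-x_0,x_0)\to\He$ with $\Phi(p,0)=F(p)$ such that $D\Phi$ is bounded with all its derivatives,
\[ d_R(\Phi(P),\Phi(Q))\gtrsim\min\{|P-Q|,1\},\qquad\text{and}\qquad \Phi^*\theta=a\,(V^\flat-xH^\flat), \]
where $a=a(p,x)\gtrsim1$.
\end{lem}

\begin{proof}
Let $\nu$ be the vector $dF_h(H)$ rotated by a right angle, and set $\Phi_0(p,s)\defl F(p)\cdot(s\nu(p),0)$. A direct computation gives
\[ \eta\defl\Phi_0^*\theta=F^*\theta+s\,dF_h\times\nu-\tfrac12s^2\,\nu\times d\nu . \]
This form has no $ds$ term. We have $|\nu|\gtrsim1$ by (T3), and
\[ \eta(H)=s|\nu|^2+O(s^2),\qquad \eta(V)=|F^*\theta|+O(s). \]
So for $|s|$ below a uniform constant we may use $x\defl-\eta(H)/\eta(V)$ as a coordinate in place of $s$. This defines $\Phi$, with $a=\eta(V)$.

At $s=0$, the form $D\Phi_0$ sends $H$ and $\partial_s$ to orthogonal vectors of length $|\nu|$ in $\R^2\times\{0\}$, and $V$ to a vector with last component $|F^*\theta|$. Hence it is uniformly invertible. The inverse function theorem gives the lower bound when $|P-Q|$ is less than a uniform constant. For the other pairs the bound follows from (T3), after decreasing $x_0$.
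\end{proof}

The images of $\partial_x$ and $H+xV$ under $d\Phi$ are horizontal. Therefore their projections
\[ b\defl\partial_x\Phi_h,\qquad b'\defl d\Phi_h(H+xV) \]
form a uniformly nondegenerate basis of $\R^2$. We write $a_0\defl a(\cdot,0)$ and $b_0\defl b(\cdot,0)$.

Fix a small $\rho>0$, depending on $\cF$. For each $o\in\rho\Z^2$ there are coordinates $(y,z)$ on the ball $\B(o,100\rho)$, vanishing at $o$ and with bounded derivatives of all orders, such that
\[ Vy=Hz=0,\qquad Hy,\,Vz\in[0.99,1.01]. \]
We call these the {\em charts}. We take $\rho$ so small that the charts are $1.1$-biLipschitz and that $a_0$ varies by a factor of at most $2$ on each ball.

An {\em $H$-strip of width $v$} is a set of the form $\{|y|\leq4\rho,\ |z-z_j|\leq v\}$ in some chart, with $|z_j|\leq2\rho$. Its {\em core} is the part where $|y|\leq2\rho$. Exchanging $y$ and $z$, we define {\em $V$-strips}. The corrugations will be supported in strips, because $H$ and $V$ need not have global first integrals with uniform bounds.

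\begin{lem}\label{strips}
There is an absolute constant $\Lambda$ such that, for all small $v$, there is a locally finite family of pairwise disjoint $H$-strips of width $v$ with the following property. Every curve with velocity $V+\kappa H$, $|\kappa|\leq3$, that is defined for a time $\Lambda v$ crosses one of the cores from side to side. The same holds with $H$ and $V$ exchanged.
\end{lem}

\begin{proof}
The square $\{|y|,|z|\leq4\rho\}$ of a chart meets the corresponding squares of at most $n_0$ charts, where $n_0$ is absolute. On that square, the $z$-coordinate of any of these charts is a function of $z$ alone, with derivative in $[0.9,1.1]$.

In every chart, cover $[-\tfrac32\rho,\tfrac32\rho]$ by consecutive intervals of length $20n_0v$. Go through all these intervals one at a time, and choose a level $z_j$ in each so that the new strip misses the earlier ones. This is possible: at most three earlier strips from each of the $n_0$ charts can interfere, and each excludes a set of levels of length at most $5v$.

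Put $\Lambda\defl60n_0$. Given a curve as in the statement, use a chart centered within $\rho$ of its initial point. Along the curve, $z$ increases at rate at least $0.99$. So it runs through one of the intervals together with a margin $v$ on both sides. Meanwhile $|y|\leq2\rho$, if $v$ is small.
\end{proof}

Next we introduce notation for functions that oscillate at a known rate. We write $A\lessapprox B$ if for every $\epsilon>0$ one has $|A|\lesssim M^\epsilon B$, with a constant depending on $\epsilon$.

\begin{defi}[The classes $\cS(m)$]
A frame $(Z,Y)$ on $\R^2$, possibly depending on $F$ and $M$, is {\em bounded} if the Euclidean components of $Z$ and $Y$ and the coefficients in $[Z,Y]=\kappa_1Z+\kappa_2Y$ are bounded, together with all their iterated derivatives along $Z$ and $Y$. Given such a frame and a function $m\geq0$, we write $\beta\in\cS(m)$ if $\beta$ and each of its iterated derivatives along $Z$ and $Y$ are pointwise $\lessapprox m$.
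\end{defi}

The Leibniz and chain rules give the following facts, which we use freely.
\begin{itemize}
\item $\cS(m)\cdot\cS(m')\subset\cS(mm')$.
\item If $\beta\in\cS(m)$ is scalar or vector valued and $0<m\lessapprox|\beta|$, then $|\beta|^\gamma\in\cS(m^\gamma)$ for all $\gamma\in\R$.
\item A function of $p$ and of finitely many members of $\cS(1)$ is in $\cS(1)$, provided that it is bounded with all its partial derivatives.
\end{itemize}

Let $\phi_t$ be the flow of $Z$. The {\em shift along $Z$ by a function $g$} is the map $p\mapsto\phi_{g(p)}(p)$.

\begin{lem}\label{shift}
Let $(Z,Y)$ be a bounded frame, let $g$ be smooth and bounded, and let $\Psi$ be the shift along $Z$ by $g$. Then
\[ d\Psi(Z)=(1+Zg)Z,\qquad d\Psi(Y)=(Yg+A)Z+BY, \]
where $A$ and $B>0$ are functions of $(p,t)$ evaluated at $t=g(p)$. For bounded $t$ they are bounded, with all their derivatives along $Z,Y,\partial_t$, and
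\[ A=O(|t|),\qquad B=1+O(|t|\sup|\kappa_2|). \]
If $1+Zg>0$, then $\Psi$ is a diffeomorphism of $\R^2$. If $g\in\cS(1)$ and $\beta\in\cS(m)$, then $\beta\circ\Psi\in\cS(m\circ\Psi)$.
\end{lem}

\begin{proof}
Define $A$ and $B$ by $d\phi_t(Y)=AZ+BY$. The formulas for $d\Psi$ follow. We have $\partial_tA=-(\kappa_1\circ\phi_t)B$ and $\partial_tB=-(\kappa_2\circ\phi_t)B$, with initial values $0$ and $1$. This gives the estimates for $A$ and $B$. Those for their derivatives follow by induction on the order, since
\[ Y(\kappa_i\circ\phi_t)=A\,(Z\kappa_i)\circ\phi_t+B\,(Y\kappa_i)\circ\phi_t. \]
If $1+Zg>0$, then $\Psi$ is a local diffeomorphism at bounded distance from the identity. It is thus a covering of the plane, hence a diffeomorphism. Finally, if $g\in\cS(1)$, each derivative of $\beta\circ\Psi$ is a combination of derivatives of $\beta$, evaluated at $\Psi(p)$, with coefficients in $\cS(1)$.
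\end{proof}

The last lemma lets us prescribe the speed of a shift, up to a factor that only depends on two constants.

\begin{lem}\label{equal}
Let $(Z,Y)$ be a bounded frame. Assume that $\varrho\in\cS(1)$ satisfies
\[ 0<\varrho\leq K\qquad\text{and}\qquad\int_0^\Lambda\varrho(\phi_tp)\,dt\geq K^{-1}\quad\text{for all }p. \]
Then there are $g,\mu\in\cS(1)$ with $1+Zg=\mu\varrho$ such that $|g|$, $\mu$ and $1/\mu$ are bounded in terms of $K$ and $\Lambda$ only.
\end{lem}

\begin{proof}
Let $\bar\varrho(p)$ be the average of $\varrho(\phi_tp)$ over $|t|\leq\Lambda$. Then $(2\Lambda K)^{-1}\leq\bar\varrho\leq K$. Set
\[ \mu(p)\defl\frac1{2\Lambda}\int_{-\Lambda}^\Lambda\frac{dt}{\bar\varrho(\phi_{-t}p)},\qquad
g(p)\defl-\frac1{2\Lambda}\int_{-\Lambda}^\Lambda\int_0^t\frac{\varrho(\phi_sp)}{\bar\varrho(\phi_{s-t}p)}\,ds\,dt. \]
These functions obey the stated bounds, and they lie in $\cS(1)$ by Lemma~\ref{shift}. On the last integrand, $Z$ acts as $\partial_s$. Hence
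\[ Zg(p)=-\frac1{2\Lambda}\int_{-\Lambda}^\Lambda\Bigl(\frac{\varrho(\phi_tp)}{\bar\varrho(p)}-\frac{\varrho(p)}{\bar\varrho(\phi_{-t}p)}\Bigr)dt=-1+\mu(p)\varrho(p).\qedhere \]
\end{proof}

\section{Smooth surfaces and their corrugations}\label{corr}

The goal of this section is the following statement. Its essential feature is that $\cF_0$ does not depend on $\cF$.

\begin{prop}\label{step}
There is a nonempty tame family $\cF_0$ with the following property. Let $\cF$ be tame, $\alpha\in(1/2,2/3)$ and $\epsilon>0$. If $M$ is large enough, then for every $F\in\cF$ there is $F^+\in\cF_0$ such that
\[ d\bigl(\delta_{M^{-\alpha}}F^+(Mp),F(p)\bigr)\leq\epsilon\qquad\text{for all }p\in\R^2. \]
\end{prop}

We use the parameters
\[ N\defl M^\alpha,\qquad T\defl\frac{N^2}M,\qquad L\defl\frac MN,\qquad v\defl\frac1{T\log M},\qquad w\defl\frac1{L\sqrt T}. \]
Thus $N=LT$ and $M=L^2T$. The assumption $1/2<\alpha<2/3$ says exactly that
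\begin{equation}\label{powers}
T=M^{2\alpha-1}\quad\text{and}\quad L/T=M^{2-3\alpha}\quad\text{are positive powers of }M.
\end{equation}
In particular $w/v\lessapprox\sqrt T/L$, which is a negative power of $M$.

Passing from $F(p)$ to $\delta_NF(p/M)$ multiplies $F^*\theta$ by $T$ and divides $dF_h$ by $L$. So before rescaling we have to divide $F^*\theta$ by $T$ and multiply the horizontal speed by $L$. Each task takes one corrugation.

Both corrugations use the same profile. Let $\chi(t)\defl\exp(-1/(1-t^2))$ for $|t|<1$ and $\chi(t)\defl0$ otherwise. Set
\[ \psi(t)\defl\chi(4t+3)-\chi(4t+1)-\chi(4t-1)+\chi(4t-3), \]
and let $\psi_1(t)\defl\int_{-1}^t\psi$ and $\psi_2(t)\defl\int_{-1}^t\psi_1$. Since $\psi$ is even and has mean zero, $\psi_1$ and $\psi_2$ are supported in $[-1,1]$. Geometrically, the graph of $\psi_1$ is a detour that encloses signed area zero. For all $j\geq0$ and $0<\epsilon<1$ we have
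\begin{equation}\label{flat}
|\chi^{(j)}|\leq C_{j,\epsilon}\,\chi^{1-\epsilon},\qquad|\psi^{(j)}|\leq C_{j,\epsilon}\,|\psi|^{1-\epsilon}.
\end{equation}

The frames $(H,V)$ and $(vV,H)$ are bounded. We denote by $\cS_1$ the classes of the second one. The first corrugation turns the orbits of $V$ into zigzags that are about $T$ times longer.

\begin{lem}\label{first}
For large $M$ there are a diffeomorphism $G$ of $\R^2$ with $G(p)-p=o(1)$, functions $\sigma,X,\mu,\tau$, and an orthonormal pair $\bt,\bn:\R^2\to\R^2$ such that the following hold, with $W\defl H+XV$.
\begin{itemize}
\item[a)] $\frac12\leq\sigma\lesssim T$ and $\sigma\in\cS_1(\sigma)$. Moreover $|X|\leq3$ and $X,\mu,\bt,\bn\in\cS_1(1)$, and $\mu$ lies between two positive absolute constants.
\item[b)] $dG(V)=\sigma\bn$ and $dG(W)=(1+o(1))\,\sigma^{-1}\bt$.
\item[c)] $\tau\in\cS_1(v)$, and
\[ \lambda\defl1+V\tau=\frac{\mu\sigma}{a_0T},\qquad \xi\defl H\tau+\lambda X\in\cS_1(1/T). \]
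\end{itemize}
\end{lem}

\begin{proof}
Take $H$-strips of width $v$ from Lemma~\ref{strips}. On a strip that belongs to the chart centered at $o$, define
\[ u\defl Tv\,a_0(o)\,\chi\Bigl(\frac y{3\rho}\Bigr)\,\psi_1\Bigl(\frac{z-z_j}v\Bigr), \]
and let $u\defl0$ off the strips. Then $u$ is smooth. Both $u$ and $Hu$ are $O(1/\log M)$ and lie in $\cS_1(1)$. Omitting the arguments of $\chi$ and $\psi$, we have
\begin{equation}\label{Vu}
Vu=T\,a_0(o)\,\chi\,\psi\,Vz.
\end{equation}
By \eqref{flat}, every derivative of $Vu$ along $vV$ and $H$ is
\[ \lesssim T|\chi\psi|^{1-\epsilon}\lesssim T^\epsilon(1+|Vu|). \]
Hence $Vu\in\cS_1(1+|Vu|)$.

Let $G$ be the shift along $H$ by $u$. By Lemma~\ref{shift} for the frame $(H,V)$, it is a diffeomorphism and
\[ dG(H)=(1+Hu)H,\qquad dG(V)=(Vu+A)H+BV. \]
Here $A=o(1)$ and $B=1+o(1)$. Both are in $\cS_1(1)$, as are $H\circ G$ and $V\circ G$, because all of them are functions of $(p,u)$ with bounded derivatives. Set
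\[ \sigma\defl|dG(V)|,\qquad\bn\defl\frac{dG(V)}\sigma,\qquad X\defl-\frac{(1+Hu)(Vu+A)}{\sigma^2}, \]
and choose $\bt$ so that $(\bt,\bn)$ is positive and orthonormal. For large $M$, the function $\sigma$ is within a factor $2$ of $1+|Vu|$. It follows that $\sigma\in\cS_1(\sigma)$, that $\bt,\bn\in\cS_1(1)$, that $X\in\cS_1(1/\sigma)$, and that $|X|\leq3$. The choice of $X$ makes $dG(W)$ orthogonal to $dG(V)$. Since the Jacobian of $G$ is $(1+Hu)B=1+o(1)$, we obtain b).

Now apply Lemma~\ref{equal} to the frame $(vV,H)$ and to $\varrho\defl\sigma/(a_0T)\in\cS_1(1)$. By \eqref{Vu} we have $\varrho\leq5$ for large $M$, and $\varrho\geq\frac15\chi(2/3)|\psi|$ on the cores. Every orbit of $vV$ crosses a core in time $\Lambda$. So the hypotheses hold with an absolute $K$. Let $g$ and $\mu$ be the resulting functions, and put $\tau\defl vg$. Then $1+V\tau=\mu\varrho$. Finally, $H\tau\in\cS_1(v)$ and $\lambda X\in\cS_1(\sigma/T)\cdot\cS_1(1/\sigma)$, which proves c).
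\end{proof}

Write $[H,V]=\kappa_1H+\kappa_2V$. Then
\[ [wW,vV]=v\kappa_1\,(wW)+w(\kappa_2-\kappa_1X-VX)\,(vV), \]
and the two coefficients lie in $\cS_1(v)$ and $\cS_1(w/v)$. Also $wW=wH+(w/v)X\,(vV)$. By \eqref{powers}, the frame $(wW,vV)$ is therefore bounded, and its bracket coefficients are $o(1)$. Its classes, which we denote by $\cS_2$, satisfy $\cS_1(m)\subset\cS_2(m)$. The formula for $wW$ shows moreover that
\begin{itemize}
\item[(*)] along an orbit of $W$, in time $O(w)$, the functions $\log\sigma$, $\bt$ and $\bn$ change by $o(1)$.
\end{itemize}

The second corrugation adds tall and thin detours to the orbits of $W$. It produces the new surface $\tilde F$, which will be parametrized by $\tilde F\circ\Gamma^{-1}$.

\begin{lem}\label{second}
For large $M$ there are smooth functions $h,x,\mu'$ and a diffeomorphism $\Gamma$ of $\R^2$ with the following properties. Let $e$ be the shift along $V$ by $h$, and set
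\[ \tilde F(p)\defl\Phi(e(p),x(p)),\qquad\omega\defl d\tilde F_h(W). \]
\begin{itemize}
\item[a)] $h$, $x$ and $\Gamma(p)-p$ are $o(1)$, and $de(V)=(1+o(1))\lambda V$.
\item[b)] $\tilde F^*\theta(W)=0$, $\ \tilde F^*\theta(V)=(1+o(1))\mu\sigma/T$, and $|d\tilde F_h(V)|\lessapprox\sqrt T$.
\item[c)] $|\omega|\gtrsim1$, the functions $\omega/|\omega|$ and $\mu'$ are in $\cS_2(1)$, and $\mu'$ lies between two positive absolute constants.
\item[d)] $d\Gamma(W)=L^{-1}\mu'|\omega|\,(\bt+o(1))$ and $d\Gamma(V)=\sigma\,(\bn+o(1))$.
\end{itemize}
\end{lem}

\begin{proof}
Take $V$-strips $\{|z|\leq4\rho,\ |y-y_j|\leq w\}$ from Lemma~\ref{strips}. For $p$ in such a strip, let $\hat p$ be the nearby point where the orbit of $W$ through $p$ meets $\{y=y_j\}$. The derivatives of $(y-y_j)/w$ along $wW$ and $vV$ are $Hy$ and $0$. By implicit differentiation, $p\mapsto\hat p$ is thus a shift along $wW$ by a bounded function of class $\cS_2(1)$. On the strip define
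\[ S(p)\defl\frac{L\,\chi(z(\hat p)/3\rho)}{\sigma(\hat p)\,|b_0(\hat p)|},\qquad f\defl w^2S\,\psi_2\Bigl(\frac{y-y_j}w\Bigr), \]
and let $f\defl0$ off the strips. Then $f$ is smooth and $WS=0$. By Lemma~\ref{shift} we have $S\in\cS_2(L)$. Using \eqref{flat} as we did for $Vu$, we also get $S\psi\in\cS_2(1+|S\psi|)$. Since $Lw=T^{-1/2}$ and $Lw^2/v\lessapprox1/L$,
\begin{gather}
f\in\cS_2(1/N),\qquad Vf\in\cS_2(1/L),\qquad Wf=wS\psi_1Hy\in\cS_2(T^{-1/2}),\label{festimates}\\
WWf-S\psi\,(Hy)^2=wS\psi_1\,WHy\in\cS_2(1).\label{WWf}
\end{gather}

Put $h\defl\tau+f\in\cS_2(v)$. Lemma~\ref{shift} for the frame $(V,H)$ gives
\[ de(V)=(\lambda+Vf)V,\qquad de(H)=(Hh+A')V+B'H, \]
where $A'$ and $B'$ are functions of $(p,h)$ with bounded derivatives, equal to $0$ and $1$ at $h=0$. As $\lambda\gtrsim1/T$, we have $Vf=o(\lambda)$ by \eqref{powers} and \eqref{festimates}. Next,
\[ de(W)=B'(H+xV),\qquad\text{where}\quad x\defl\frac{A'+\xi+Wf}{B'}\in\cS_2(T^{-1/2}). \]
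By Lemma~\ref{collar} we get $\tilde F^*\theta(W)=0$ and
\[ \tilde F^*\theta(V)=a(e,x)\,(\lambda+Vf)=(1+o(1))\,a_0\lambda. \]
Moreover $|d\tilde F_h(V)|\lesssim1+|Vx|\lessapprox T^{-1/2}/v\lessapprox\sqrt T$. This proves b) and the claims in a) about $h$, $x$ and $e$.

We turn to the horizontal velocity
\[ \omega=B'\,b'(e,x)+(Wx)\,b(e,x). \]
The function $Wh=\xi-X+Wf$ is in $\cS_2(1)$, hence so are $WA'$ and $WB'$. By Lemma~\ref{first}~c) we have $W\xi\in\cS_1(1/(Tv))=\cS_1(1)$. Together with \eqref{WWf} this gives
\[ Wx=s+r,\qquad s\defl\frac{S\psi\,(Hy)^2}{B'}\in\cS_2(1+|s|),\qquad r\in\cS_2(1), \]
with $s=0$ off the strips. Thus $\omega\in\cS_2(1+|s|)$. Since $(b,b')$ is uniformly nondegenerate, $|\omega|\gtrsim1+|s+r|$, and so $1+|s|\lessapprox|\omega|$. Therefore $|\omega|\in\cS_2(1+|s|)$ and $\omega/|\omega|\in\cS_2(1)$.

Consider $\varrho'\defl\sigma|\omega|/L$. It belongs to $\cS_2(1)$, because $\sigma(1+|s|)\lesssim L$. By \eqref{powers} we have $\sigma(1+|r|)/L=o(1)$. Using (*) and the definition of $S$, we find
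\[ \varrho'=\chi\bigl(z(\hat p)/3\rho\bigr)\,|\psi|\,(Hy)^2+o(1) \]
on the strips, and $\varrho'=o(1)$ elsewhere. Every orbit of $wW$ crosses a core in time $\Lambda$. So Lemma~\ref{equal} applies to $(wW,vV)$ and $\varrho'$ with an absolute $K$. Call the resulting functions $g'$ and $\mu'$. Now c) holds.

Let $E$ be the shift along $wW$ by $g'$. By Lemma~\ref{shift} it is a diffeomorphism, and
\[ dE(W)=\mu'\varrho'\,W,\qquad dE(V)=(1+o(1))V+o(1)W, \]
the last coefficient being $\lessapprox w/v$. Set $\Gamma\defl G\circ E$. Then $\Gamma(p)-p=o(1)$, and d) follows from Lemma~\ref{first}~b) and (*).
\end{proof}

We now check that different sheets of the new surface stay apart at the scale $1/N$.

\begin{lem}\label{apart}
There is $R\geq1$, independent of $F$ and $M$, such that for large $M$
\[ d(\tilde F(p),\tilde F(p'))\leq\frac1N\quad\Longrightarrow\quad|\Gamma(p)-\Gamma(p')|\leq\frac RM. \]
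\end{lem}

\begin{proof}
Let $P\defl(e(p),x(p))$ and $P'\defl(e(p'),x(p'))$. Call a path in the domain of $\Phi$ {\em Legendrian} if its image is horizontal. By Lemma~\ref{collar}, a geodesic from $\tilde F(p)$ to $\tilde F(p')$ is the image of a Legendrian path from $P$ to $P'$ of length $O(1/N)$. In particular $p'-p=o(1)$, and we can work in a single chart centered within $\rho$ of $p$. Note that $e$ preserves the coordinate $y$.

Along a Legendrian path we have $dz=m\,dy$, where $m\defl x\,Vz/Hy$ is a Lipschitz function. Hence a Legendrian path that starts at $P$ satisfies
\begin{equation}\label{area}
|\Delta z-m(P)\Delta y|\lesssim(\text{length})\cdot(\text{total variation of }y).
\end{equation}

Follow the orbit of $W$ from $p$ to the point $p''$ with $y(p'')=y(p')$. This takes time $O(1/N)$. Let $l$ be the integral of $|\omega|$ over this arc. The map $(e,x)$ sends the arc to a Legendrian path of length $O(l)$ on which $y$ is monotone. Our two Legendrian paths have the same $\Delta y$, so \eqref{area} gives
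\[ |z(e(p''))-z(e(p'))|\lesssim(l+N^{-1})/N. \]
The points $p''$ and $p'$ are joined by a segment $J$ of an orbit of $V$, and $e$ stretches $J$ by the factor $(1+o(1))\lambda\gtrsim\sigma/T$. As $N=LT$, we obtain
\begin{equation}\label{J}
\operatorname{length}(J)\leq2\int_J\sigma\lesssim\frac{l+N^{-1}}L.
\end{equation}

By Lemma~\ref{second}~b) we have $|d\tilde F_h(V)|=o(L)$. Thus $|\tilde F_h(p'')-\tilde F_h(p')|=o(l+N^{-1})$. On the other hand $1/N=w/\sqrt T$, so by Lemma~\ref{second}~c) the direction of $\omega$ changes by $o(1)$ between $p$ and $p''$. Therefore
\[ \tfrac12\,l\leq|\tilde F_h(p'')-\tilde F_h(p)|\leq N^{-1}+o(l+N^{-1}), \]
and $l\leq3/N$ for large $M$. Lemma~\ref{second}~d) and \eqref{J} now yield
\[ |\Gamma(p)-\Gamma(p')|\lesssim\frac lL+\int_J\sigma\lesssim\frac1{NL}=\frac1M.\qedhere \]
\end{proof}

It remains to rescale and to smooth.

\begin{proof}[Proof of Proposition~\ref{step}]
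Define
\[ F^\sharp(q)\defl\delta_N\tilde F\bigl(\Gamma^{-1}(q/M)\bigr). \]
By Lemma~\ref{second}~a),
\begin{equation}\label{close}
d\bigl(\delta_{1/N}F^\sharp(Mp),F(p)\bigr)=o(1).
\end{equation}
By Lemma~\ref{second}~d), the change of variables $q=M\Gamma(p)$ sends the vectors
\[ W'\defl\frac{W}{N\mu'|\omega|}\qquad\text{and}\qquad V'\defl\frac V{M\sigma} \]
to $\bt+o(1)$ and $\bn+o(1)$. By Lemma~\ref{second}~b), the form $D(\delta_N\tilde F)$ sends them to $(\omega/(\mu'|\omega|),0)$ and $(0,\mu)+o(1)$. Hence $DF^\sharp(q)=\ell_q+o(1)$, where the linear map $\ell_q:\R^2\to\R^3$ is given by
\[ \ell_q(\bt)=\Bigl(\frac{\omega}{\mu'|\omega|},0\Bigr),\qquad\ell_q(\bn)=(0,\mu). \]
This map is biLipschitz with an {\em absolute} constant. Its matrix, as a function of $p$, is in $\cS_2(1)$. So its derivatives along $W'$ and $V'$ are
\[ \lessapprox\frac1{Nw}+\frac1{Mv}\lessapprox\frac1{\sqrt T}+\frac1{L^2}. \]
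Consequently $q\mapsto\ell_q$ has Lipschitz constant $o(1)$.

Let $F_q(k)\defl F^\sharp(q)^{-1}F^\sharp(q+k)$. We have shown that $DF_q=\ell_q+o(1)$ on $\B(0,R+2)$. The horizontal part of $\ell_q$ has rank one, so $(F_q)_h\times d(F_q)_h=o(1)$ there. By the formula for $\theta$,
\[ \|F_q-\ell_q\|_{C^1(\B(0,R+2))}=o(1). \]

Fix once and for all an even mollifier $\zeta$ supported in the unit ball. Define $F^+\defl F^\sharp*\zeta$, using the linear structure of $\R^3$. Left translations of $\He$ are affine maps of $\R^3$, so
\[ F^\sharp(q)^{-1}F^+(q+\cdot)=F_q*\zeta=\ell_q+(F_q-\ell_q)*\zeta. \]
On $\B(0,R+1)$ the last term is $o(1)$ in $C^1$. As soon as $|F_q-\ell_q|\leq1$, its derivatives of every order $j$ are bounded by constants that depend on $j$ only. Evaluating at $0$, we see that $d(F^+,F^\sharp)=o(1)$ and that $F^+$ satisfies (T1) and (T2) with absolute constants.

The $C^1$ estimate also gives (T3), with an absolute constant, for pairs with $|q-q'|\leq R$. If $|q-q'|>R$, then $d(F^\sharp(q),F^\sharp(q'))>1$ by Lemma~\ref{apart}. Hence $d(F^+(q),F^+(q'))\geq1/2$, and (T3) holds again with an absolute constant.

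Let $\cF_0$ be the family of all maps that satisfy (T1)--(T3) with these absolute constants. Then $F^+\in\cF_0$ for large $M$, and the required estimate follows from \eqref{close}. The family $\cF_0$ is nonempty, since the construction applies to the tame family that consists of the single map $(s,t)\mapsto((s,0),t)$.
\end{proof}

\section{Snowflake planes and their hyperbolic extensions}\label{limit}

Since $\cF_0$ is itself tame, Proposition~\ref{step} can be iterated with one fixed value of $M$.

\begin{proof}[Proof of Theorem~\ref{main}~i)]
Let $c$ be the constant in (T3) for $\cF_0$. Apply Proposition~\ref{step} with $\cF=\cF_0$ and $\epsilon=c/8$, and fix a suitable $M$ with $N=M^\alpha\geq2$. Choose $F_0\in\cF_0$ and set
\[ F_{k+1}\defl F_k^+,\qquad\bar F_k(p)\defl\delta_{N^{-k}}F_k(M^kp). \]
Then $d(\bar F_{k+1},\bar F_k)\leq\epsilon N^{-k}$. So the maps $\bar F_k$ converge uniformly to a map $\bar F$ with $d(\bar F,\bar F_k)\leq\frac c4N^{-k}$.

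Given $p,q$ with $0<|p-q|\leq1$, choose $k\geq0$ with $1\leq M^k|p-q|<M$. By (T3) and (T1),
\[ cN^{-k}\leq d(\bar F_k(p),\bar F_k(q))\leq C_MN^{-k}, \]
where $C_M$ does not depend on $k$. It follows that
\[ \tfrac c2N^{-k}\leq d(\bar F(p),\bar F(q))\leq(C_M+c)N^{-k}. \]
Since $N^{-k}\leq|p-q|^\alpha\leq N^{1-k}$, this is \eqref{snow} for $|p-q|\leq1$.

The maps $p\mapsto\delta_{j^\alpha}\bigl(\bar F(0)^{-1}\bar F(p/j)\bigr)$ satisfy \eqref{snow} for $|p-q|\leq j$, with the same constant. By the Arzel\`a-Ascoli Theorem, a subsequence converges as $j\to\infty$ to an $\alpha$-snowflake embedding of the whole plane.
\end{proof}

By \cite[Theorem 1.2]{LZ}, the planes just constructed meet many vertical lines in sets that contain a Cantor set.

Let $\He_n=(\R^2)^n\times\R$ be the $n$th Heisenberg group. It contains $n$ commuting copies $\iota_1(\He),\dots,\iota_n(\He)$ of $\He$, which share its center, and each $\iota_j$ is a biLipschitz embedding.

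\begin{lem}\label{product}
For all $n\geq1$ and $\alpha\in(1/2,2/3)$ there is an $\alpha$-snowflake embedding $\Psi:\R^{n+1}\to\He_n$.
\end{lem}

\begin{proof}
Let $F:\R^2\to\He$ be an $\alpha$-snowflake embedding. Since $1/2<\alpha<1$, a von Koch curve provides an $\alpha$-snowflake embedding $\gamma_h:\R\to\R^2$, see \cite{Assouad}. As in \cite[Lemma 3.1]{LZ}, we lift it to a curve $\gamma$ in $\He$ by its signed area, $\gamma_z(t)\defl\frac12\int_0^t\gamma_h\times d\gamma_h$. By Young's theorem \cite{Young} the integral exists and
\[ \bigl|\gamma_z(t)-\gamma_z(s)-\tfrac12\gamma_h(s)\times\gamma_h(t)\bigr|\leq C|t-s|^{2\alpha}. \]
So $\gamma$ is $\alpha$-H\"older for $d$. For $p\in\R^2$ and $t=(t_2,\dots,t_n)$ define
\[ \Psi(p,t)\defl\iota_1(F(p))\,\iota_2(\gamma(t_2))\cdots\iota_n(\gamma(t_n)). \]
The factors commute, so the upper bound in \eqref{snow} follows from the triangle inequality. Let $D\defl d(\Psi(p,t),\Psi(p',t'))$. Projecting to $(\R^2)^n$ gives $|t-t'|^\alpha\lesssim D$. The triangle inequality then gives
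\[ |p-p'|^\alpha\lesssim d(F(p),F(p'))\lesssim D+|t-t'|^\alpha\lesssim D.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hyp}]
In horospherical coordinates, $\RH^{n+1}=\R^n\times(0,\infty)$ and $\CH^n=\He_{n-1}\times(0,\infty)$. In both cases the vertical lines are geodesics with arclength $\log r$. Left translations act by isometries, and so do the dilations $(p,r)\mapsto(\delta_tp,tr)$. By Gromov hyperbolicity one has the standard formula
\[ \dist((p,r),(q,s))=2\log\frac{d(p,q)+\max\{r,s\}}{\sqrt{rs}}+O(1), \]
where $d$ is the Euclidean or the Carnot-Carath\'eodory distance, compare \cite{BS}. Let $\Psi:\R^n\to\He_{n-1}$ be given by Lemma~\ref{product}, and set
\[ \iota(p,r)\defl(\Psi(p),r^\alpha). \]
The quantity $d(\Psi(p),\Psi(q))+\max\{r,s\}^\alpha$ is comparable to $(|p-q|+\max\{r,s\})^\alpha$. This proves ii).

For $n=2$ we obtain quasi-isometric embeddings of $\RH^m\subset\RH^3$ for all $m\leq3$. The values $m\geq4$ were excluded in the introduction. This proves i).
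\end{proof}

\section{On the range of exponents}\label{range}

The cases $\alpha<1/2$ and $\alpha>2/3$ of Theorem~\ref{main}~ii) follow from a dimension count and from \cite{Gromov}. The argument below covers the two endpoints as well.

We use the blow-up theorem of Franchi, Serapioni and Serra Cassano \cite{FSSC}. It states that if $\Omega\subset\He$ has locally finite horizontal perimeter, then for almost every $P$ with respect to the perimeter measure the sets $\delta_{1/r}(P^{-1}\Omega)$ converge in $L^1_{\rm loc}$, as $r\to0$, to a half-space bounded by a vertical plane.

\begin{proof}[Proof of Theorem~\ref{main}~ii)]
Let $F:\R^2\to\He$ satisfy \eqref{snow}. The set $\Sigma\defl F(\R^2)$ is closed, and its Hausdorff measure of dimension $2/\alpha$ is positive and locally finite. For $P=F(p)$, the maps
\[ q\mapsto\delta_{1/r}\bigl(P^{-1}F(p+r^{1/\alpha}q)\bigr) \]
satisfy \eqref{snow} with the same constant. Along some sequence $r_i\to0$ they converge locally uniformly to an $\alpha$-snowflake embedding $F_P$. By the lower bound in \eqref{snow}, the image of $F_P$ contains every limit of points of the sets $\Sigma_i\defl\delta_{1/r_i}(P^{-1}\Sigma)$.

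Assume that $\alpha\leq1/2$. The Haar measure of $\He$ is its $4$-dimensional Hausdorff measure. So $\alpha=1/2$ and $\Sigma$ has positive Haar measure. If $P$ is a density point of $\Sigma$, then $F_P$ is onto. It is then a homeomorphism from $\R^2$ to $\R^3$, which is absurd.

Assume that $\alpha\geq2/3$. Then $\Sigma$ has locally finite $3$-dimensional Hausdorff measure. By the Jordan-Brouwer Theorem its complement has two components. Let $\Omega$ be one of them. A compact part of $\Sigma$ can be covered by finitely many arbitrarily small balls whose radii $s_j$ have $\sum s_j^3$ bounded. Cutting off the characteristic function of $\Omega$ near these balls, we approximate it locally in $L^1$ by functions whose horizontal gradients have integral $O(\sum s_j^3)$. So $\Omega$ has locally finite perimeter. The perimeter measure is carried by $\Sigma$. It is not zero, because both components have positive volume.

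Choose $P\in\Sigma$ where the blow-up theorem applies, and let $\Pi$ be the limiting vertical plane. For large $i$, any given ball centered on $\Pi$ meets both the dilated copy of $\Omega$ and its complement, hence it meets $\Sigma_i$. Thus $\Pi\subset F_P(\R^2)$. Since $\Pi$ has Hausdorff dimension $3$, this forces $\alpha=2/3$. But $\Pi$ contains a horizontal segment, which has dimension $1$. Its preimage under $F_P$ is an arc in $\R^2$ of Hausdorff dimension $2/3$, a contradiction.
\end{proof}

\end{document}
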